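# Every Latin square has asymptotically the same number of near-transversals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Latin square of order $n$ has $(e^{-1/2}+o(1))\,n!^2/n^{n-2}$ partial transversals with $n-1$ cells. More generally, we count the partial transversals of every size less than $n$ up to a factor $1+O(n^{-c})$. It follows that every Latin square has at most $(e^{-1/2}+o(1))\,n!^2/n^{n-1}$ transversals, which is sharp whenever $n\not\equiv2\pmod 4$.

## 1. Introduction

A *partial transversal* of a Latin square of order $n$ is a set of cells with no repeated row, column or symbol. It is a *transversal* if it has $n$ cells, and a *near-transversal* if it has $n-1$.

Asymptotic formulas have been known for special squares. The table of an abelian group whose elements sum to zero has $(e^{-1/2}+o(1))n!^2/n^{n-1}$ transversals. This is due to Eberhard, Manners and Mrazović [2] for odd $n$ and to Eberhard [1] in general. The method was later extended to all finite groups [3] and to quasirandom Latin squares [4].

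For arbitrary Latin squares, the best previous results are as follows.

- Montgomery [10], improving on [7], proved that every large Latin square has a near-transversal. This is the Ryser–Brualdi–Stein conjecture for large even $n$.
- Tang and Zhao, as reported in [8, §2.1], counted near-transversals up to a factor $\exp(O(n^{1-c}))$.
- Lee [8] showed that the total number of partial transversals is $(n/e^2)^n\exp((3+o(1))n^{2/3})$.
- Taranenko [13] and Glebov and Luria [5] showed that the maximum number $T(n)$ of transversals is $(n/e^2)^ne^{o(n)}$.

Write $(n)_k=n(n-1)\cdots(n-k+1)$.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for every Latin square of order $n$ and every $0\le k\le n-1$, the number of partial transversals with $k$ cells is*
$$\left(e^{-k^2/2n^2}+O(n^{-c})\right)\frac{(n)_k^3}{k!\,n^k}.$$
*The implied constant is absolute. In particular, the number of near-transversals is*
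$$\left(e^{-1/2}+O(n^{-c})\right)\frac{n!^2}{n^{n-2}}.$$

**Corollary 2.** *We have $T(n)\le(e^{-1/2}+O(n^{-c}))\,n!^2/n^{n-1}$, with equality for $n\not\equiv2\pmod4$. The table of any abelian group whose elements sum to zero attains this asymptotic value.*

**Corollary 3.** *Every Latin square of order $n$ has*
$$(1+o(1))\,\frac{n^{1/3}}{\sqrt{3e}}\left(\frac n{e^2}\right)^n\exp\left(3n^{2/3}-\tfrac12n^{1/3}\right)$$
*partial transversals. A uniformly random one misses any given row, column or symbol with probability $(1+o(1))n^{-1/3}$.*

The last assertion is Kahn's conjecture on random matchings, restricted to Latin squares. That conjecture is false for general linear hypergraphs, and [8] proves an averaged form.

Theorem 1 implies both Montgomery's theorem and the abelian group asymptotic quoted above, and its proof uses neither. It fails for $k=n$, since cyclic groups of even order have no transversals. We do not prove Ryser's conjecture that squares of odd order have a transversal.

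**Method.** We compare the numbers of partial transversals of consecutive sizes by switchings. When few rows are uncovered, we explore switchings of logarithmic length. Each one would enlarge the partial transversal if one particular cell belonged to it. These required cells are spread widely over the square, and an entropy argument shows that the expected fraction $1/n$ of them are present.

We borrow four ideas: random-order entropy bounds [11, 5], expansion of alternating paths [7], spread approximation [6], and contraction of relations between counts, in the spirit of [9].

## 2. Setup

Throughout, $n$ is large. View the square as a set $L\subset X\times Y\times Z$ of $n^2$ *edges* on $V=X\sqcup Y\sqcup Z$. Two vertices $u,v$ in different parts lie in exactly one edge, whose third vertex we call $u*v$. Let $e(U)$ count the edges inside $U$.

A matching $M$ has *level* $m$ if it has $k=n-m$ edges. Its uncovered vertices are *holes*. They form a set $S=A\cup B\cup C$, with $m$ vertices in each of $X,Y,Z$. Let $N_m$ count the matchings of level $m$, and let $N(S)$ count those with hole set $S$. Put
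$$\zeta_m=\frac{k!^2}{n^k},\qquad I_m=\binom nm^3\zeta_m=\frac{(n)_k^3}{k!\,n^k},\qquad \nu_m=\frac{N_m}{I_m},\qquad q_m=\frac n{m^3}\,\mathbb E\,e(S),$$
where the expectation is over a uniform matching of level $m$. Since $(k+1)N_{m-1}=N_m\mathbb E e(S)$,
$$\nu_{m-1}=q_m\nu_m,\qquad \nu_n=1.\tag{1}$$

Let $(H_m)$ be the assertion that $1/2\le\nu_j\le2$ for all $j\ge m$. Fix
$$\theta=1/200,\qquad m_0=\lceil n^{10^{-6}}\rceil .$$

**Proposition A.** *If $m\ge n^{0.95}$ and $(H_m)$ holds, then $q_m=1-k/n^2+O(n^{-1.02})$.*

**Proposition B.** *If $m_0\le m\le n^{0.95}$ and $(H_m)$ holds, then $q_m=1+O(1/n)$.*

**Proposition C.** *If $(H_{m_0})$ holds, then $\nu_m=\nu_{m_0}+O(n^{-c})$ for $1\le m\le m_0$.*

By (1) and downward induction, Propositions A and B give $(H_m)$ and $\nu_m=e^{-k^2/2n^2}+O(n^{-0.02})$ for $m\ge m_0$. Proposition C then proves Theorem 1.

### States and pivots

A *state* is a matching together with orderings of $A$, $B$ and $C$. The positions in these orderings are *slots*, and the $i$th holes of the three parts form the *hole triple* $\tau_i$. The set $\Omega_m$ of states of level $m$ satisfies
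$$|\Omega_m|=\nu_m(n)_m^3\zeta_m,\qquad \frac{|\Omega_{m-1}|}{|\Omega_m|}=\frac{q_m}{n(n-m+1)}.\tag{2}$$

Take two slots in different parts, holding $p$ and $p'$. Their *query* is $v=p*p'$. The *pivot* on these slots does nothing if $v$ is a hole. Otherwise it replaces the edge of $M$ through $v$ by $pp'v$, and puts the two newly uncovered vertices in the two slots. Every pivot is an involution of $\Omega_m$.

### Standard tools

An edge of $L\setminus M$ inside $V(M)$ meets three different edges of $M$. So if $V_j$ is the union of $j$ random edges of $M$, then
$$\mathbb E\,e(V_j)=j+\frac{(j)_3}{(k)_3}\bigl(e(V(M))-k\bigr).\tag{3}$$
We also use $\prod_{j\ge1}(1+n/j^2)\le e^{\pi\sqrt n}$, the inequalities of Hoeffding and Pinsker, and the following two results.

*Matrix Bernstein* [14, Theorem 1.6]. Let $W_i$ be independent mean-zero $n\times n$ matrices of operator norm at most $1$. If $\sum\mathbb EW_iW_i^*$ and $\sum\mathbb EW_i^*W_i$ have norm at most $h$, then
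$$\mathbb P\Bigl(\Bigl\|\sum W_i\Bigr\|\ge t\Bigr)\le2ne^{-t^2/3h}\qquad(0\le t\le h).$$

*Talagrand's inequality* [12]. A convex function of independent Bernoulli variables, $1$-Lipschitz in the Euclidean norm, exceeds its median by $t$ with probability at most $4e^{-t^2/16}$.

For $y\in Y$, let $T_y$ be the $X\times Z$ matrix with entries $1_{xyz\in L}-1/n$, and put $T_P=\sum_{y\in P}T_y$. Then $\|T_y\|\le1$ and $T_Y=0$. We use the same notation for the other parts.

Let $P$ be a uniform $s$-subset of $Y$, and let $h=\min(s,n-s)$. Sampling independently with probability $s/n$ and conditioning on the size gives
$$\mathbb P(\|T_P\|\ge t)\le4n^2e^{-t^2/3h}\qquad(0\le t\le h).\tag{4}$$

## 3. Many holes: proof of Proposition A

Assume $m\ge n^{0.95}$ and $(H_m)$. For $v\in V$, let $r(v)$ count the edges through $v$ whose other two vertices are holes. Call $S$ *regular* if
$$\max_v|r(v)-m^2/n|,\ \|T_A\|,\ \|T_B\|,\ \|T_C\|\le n^{0.77},\qquad \sum_v(r(v)-m^2/n)^2\le n^{-1.68}m^4.$$

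**Lemma 3.1.** *A uniform matching of level $m$ has a regular hole set with probability $1-n^{-\omega(1)}$.*

*Proof.* On $Z$, the vector $r-m^2/n$ equals $T_B^*1_A=-T_B^*1_{X\setminus A}$. Also $|r(v)-m^2/n|\le k$ and $\|T_B\|\le k$. So every $S$ is regular if $k\le n^{0.77}$. Assume $k>n^{0.77}$.

Put $R=20k+5n^2(\log n)^2/k$, and let $\mathcal F$ be the family of matchings with $e(V(M))\ge k^3/n+R$. List the edges of a uniform member of $\mathcal F$ in random order, and let $V_i$ be the union of the first $i$. Inclusion–exclusion gives
$$e(V_i)+e(V\setminus V_i)=\bigl(i^3+(n-i)^3\bigr)/n.$$
With $\gamma_i=(i)_3/(k)_3$, equation (3) yields
$$\mathbb E\,e(V\setminus V_i)\le(n-i)^3/n+4k-\gamma_iR.$$
The next edge lies in $V\setminus V_i$. The entropy chain rule and Jensen's inequality therefore give
$$\log\frac{|\mathcal F|}{I_m}\le\sum_{i<k}\frac{n(4k-\gamma_iR)}{(n-i)^3}\le\Bigl(4k-\frac R5\Bigr)\frac k{n^2}=-(\log n)^2.$$
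For the second inequality, $\gamma_i$ and $(n-i)^{-3}$ are both nondecreasing, and $\gamma_i$ has mean at least $1/5$.

Now fix $S$ with $e(V\setminus S)\le k^3/n+R$, and list a uniform perfect matching of $V\setminus S$ in random order. By (3), when $j$ edges remain, the expected number of candidates for the next edge is at most
$$(j^3/n)(1+nR/k^3)(1+n/j^2).$$
The same entropy bound gives $N(S)\le e^K\zeta_m$, where
$$K=4\sqrt n+5n^3(\log n)^2/k^3.$$
Since $N_m\ge I_m/2$, it suffices to show that a uniformly chosen *set* $S$ is irregular with probability $O(n^2e^{-2K})$.

Let $h=\min(k,m)$ and $\Delta=3\sqrt{hK}=O(n^{3/4})$. By Hoeffding's inequality and (4), the first four quantities in the definition of regularity are at most $\Delta$, with the required probability.

Fix $B$ with $\|T_B\|\le\Delta$. Sample $A$ independently with probability $p=m/n$, conditioning on its size afterwards. The function $\|T_B^*1_A\|_2$ is convex and $\Delta$-Lipschitz, with mean square $(np(1-p))^2\le h^2$. By Talagrand's inequality it is $O(h+K\sqrt h)$, with the required probability. This is $O(\sqrt{nm})$ if $m\le n/2$, and $O(n^{1.08})$ otherwise. In both cases it is $o(n^{-0.84}m^2)$. The other parts are symmetric. ∎

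### Three simultaneous pivots

Given $M$, choose independent uniform pairs
$$\xi_1=(a,b')\in A\times B,\qquad \xi_2=(b,c')\in B\times C,\qquad \xi_3=(c,a')\in C\times A.$$
The *support* of a pair consists of its two holes, its query, and the edge of $M$ through the query, if there is one. Its *output* is the vertex that replaces its first coordinate when we pivot on that pair alone. Write $\mathbf i=(a,b,c)$, and write $\mathbf o$ for the triple of outputs. Let $J$ be the number of intersecting pairs of supports.

When $J=0$, performing all three pivots preserves the supports and exchanges $\mathbf i$ with $\mathbf o$. This is an involution, so for uniform $M$,
$$q_m=n\mathbb P(\mathbf o\in L)+n\mathbb P(\mathbf i\in L,\ J>0)-n\mathbb P(\mathbf o\in L,\ J>0).\tag{5}$$
By Lemma 3.1 we may estimate each term for a fixed $M$ with regular hole set. Below, $\approx$ means equality up to a factor $1+O(n^{-0.08})$. Thus $r(v)\approx m^2/n$ and $e(S)\approx m^3/n$.

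**First term.** The output of $\xi_1$ is a given hole $x$ with probability $r(x)/m^2$. It is the row of a given edge $xyz\in M$ with probability $r(z)/m^2$. Write the three output laws as $(1+\delta_i)/n$. Each $\delta_i$ has mean zero and root mean square at most $n^{-0.34}$. The coordinates of a uniform edge are pairwise independent, so Cauchy–Schwarz gives
$$n\mathbb P(\mathbf o\in L)=1+\mathbb E_{xyz\in L}\,\delta_1(x)\delta_2(y)\delta_3(z)=1+O(n^{-1.02}).$$

**Second term.** The supports of $\xi_1$ and $\xi_2$ meet exactly when one of the following holds:
$$b'=b,\qquad b*c'=a,\qquad a*b'=c',\qquad\text{both queries lie in one edge of }M.\tag{6}$$
Condition on $\mathbf i\in L$. Then $b*c'=a$ is equivalent to $c'=c$. So $\{J>0\}$ is the union of the first, third and fourth events in (6) and their cyclic images. Any two of these nine events intersect with probability $O(m^{-2})$.

The first event has probability $1/m$, and the third has probability $\approx1/n$. For the fourth, fix $xyz\in M$. There are $r(z)$ holes $a$ with $a*z\in B$, and $r(x)$ holes $b$ with $b*x\in C$. The number of such pairs $(a,b)$ with $a*b\in C$ is
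$$r(z)r(x)m/n+O(\|T_C\|m^2/n)\approx m^5/n^3.$$
Hence the fourth event has conditional probability $\approx k/n^2$, and
$$n\mathbb P(\mathbf i\in L,\ J>0)=\frac3m+\frac3n+\frac{3k}{n^2}+O(n^{-1.02}).$$

**Third term.** Unconditionally, the events in (6) have probabilities $\approx1/m$, $1/n$, $1/n$ and $k/n^2$, with intersections $O(m^{-2})$. Given $\xi_1$ and $\xi_2$, the probability that $\mathbf o\in L$ is $\approx1/n$. Thus
$$n\mathbb E[J1_{\mathbf o\in L}]=\frac3m+\frac6n+\frac{3k}{n^2}+O(n^{-1.02}).$$
We must subtract $n\mathbb E[(J-1)_+1_{\mathbf o\in L}]$.

Condition on a value $\mathbf o=xyz\in L$, which has probability $\approx n^{-3}$. The three pairs remain independent. Each support now has a fixed part: its output if that is a hole, and otherwise the edge of $M$ through its output. It also has two random holes, each of which takes any given value with probability $O(n/m^2)$.

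If $\mathbf o\in M$, then $J=3$. Otherwise the fixed parts are disjoint, and $J\ge2$ requires one support to meet both others. Apart from events of probability $O(n^2/m^4)$, its two random holes must be the other two outputs. For $\xi_1$ this means that $x,y,z$ are all holes and $b'=y$, which has probability $\approx n/m^2$. Therefore
$$n\mathbb E[(J-1)_+1_{\mathbf o\in L}]=\frac{2k+3e(S)n/m^2}{n^2}+O(n^{-1.02})=\frac{2k+3m}{n^2}+O(n^{-1.02}).$$

Substituting in (5) gives
$$q_m=1-\frac3n+\frac{2k+3m}{n^2}+O(n^{-1.02})=1-\frac k{n^2}+O(n^{-1.02}).\qquad∎$$

## 4. Polynomially many holes: proof of Proposition B

A *pinning* $U$ prescribes distinct values for some slots, and the other slots are *free*. Let $\Omega_j(U)$ be the set of states of level $j$ that obey $U$.

A *pool* $P$ is a set of $s$ slots in $Y$, which we identify with their contents. A state is *$\mu$-good* for $P$ if

- $\|T_P\|\le\mu s$, and
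- for each $v\in X\cup Z$, at most $\mu s$ elements $b\in P$ make $v*b$ a hole.

Let $G_j^\mu(U)$ count the $\mu$-good states in $\Omega_j(U)$. Everything below also applies with the parts permuted.

The edges and hole triples of a state partition $V$ into $n$ *blocks*. Let $\sigma:Z\to X$ send each symbol to the row in its block. The *walk* from $x_0\in X$ with *helpers* $b_1,b_2,\dots\in B$ is
$$z_i=x_{i-1}*b_i,\qquad x_i=\sigma(z_i).$$
For a fixed helper, a step is a permutation of $X$.

A walk from a hole is *clean* if the $b_i$ are distinct and the $z_i$ are distinct and covered. A clean walk is carried out by pivoting the slot of $x_0$ with the slots of $b_1,b_2,\dots$ in turn.

Fix the constant $d=12\cdot10^6/\theta$.

**Lemma 4.1.** *Suppose $1/s\le\lambda\le m_0^{-\theta/3}$ and $\mu\le3\lambda$.*

*(a) In a $\mu$-good state, a walk with $d$ independent uniform helpers from $P$ ends at any given row with probability $1/n+O(n^{-3})$. If it starts at a hole, it is clean with probability $1-O(\lambda)$. Carrying out a clean walk leaves a $(\mu+2d/s)$-good state.*

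*(b) Suppose $P$ is free in $U$, and $U^-$ is obtained by freeing one $X$-slot of $U$. If $\mu+2d/s\le3\lambda$, then*
$$G_j^\mu(U)\le\frac{1+O(\lambda)}n\,G_j^{\mu+2d/s}(U^-).$$

*Proof.* (a) The transition matrix is doubly stochastic and has norm at most $\mu$ on vectors of mean zero. Also $\mu^d\le n^{-3}$. Each step violates cleanliness with probability at most $\mu+2d/s$. A clean walk changes $d$ elements of $P$, one element of $A$, and no element of $C$.

(b) Let $x$ be the value pinned in that slot. Each state counted on the left has $(1-O(\lambda))s^d$ sequences of helper slots giving a clean walk from $x$. For each sequence, carrying out the walk is injective. In the resulting state, the reversed sequence gives a walk from the new occupant of the slot to $x$. By (a), a given resulting state has at most $(1/n+O(n^{-3}))s^d$ such sequences. ∎

The next lemma creates a good pool of size $t^2$ at the cost of only $t$ levels.

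**Lemma 4.2.** *Let $m_0\le m\le2n^{0.95}$, and put $\lambda=m^{-\theta}$, $t=\lceil\lambda^{-3}\rceil$ and $s_1=\lceil\lambda^{-13}\rceil$. Suppose $m\le j\le2m$ and $U$ leaves at least $s_1$ slots of $Y$ free. Then some pool of $t^2$ free slots satisfies*
$$G_{j+t}^\lambda(U)\ge|\Omega_j(U)|.$$

*Proof.* Fix $s_1$ free $Y$-slots and a state in $\Omega_j(U)$. Run $t$ walks of length $t$ from independent uniform rows, choosing all helper slots independently from the $s_1$ slots. Given the helper slots, the walks are independent and each visited block is uniform.

With probability $1-O(t^4/s_1+t^2j/n)=1-o(1)$, the helper slots are distinct and the visited blocks, including the initial ones, are distinct edges of $M$. In that case, delete the $t$ initial edges, put their vertices in new slots, and carry out the walks. Let $P$ consist of the used helper slots. They now contain the $Y$-vertices $y_{p,i}$ of the noninitial blocks, where $p$ indexes the walk.

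Given the helper slots, the matrices $t^{-1}\sum_iT_{y_{p,i}}$ are independent, have mean zero, and have norm at most $1$. So $\|\sum_{p,i}T_{y_{p,i}}\|\le\lambda t^2$, except with probability $2ne^{-\lambda^2t/3}=o(1)$.

Similarly, since $j/n\le\lambda/4$, Hoeffding's inequality gives the following with probability $1-o(1)$: for every $v\in X\cup Z$, at most $\lambda t^2/2$ of the vertices $v*y_{p,i}$ are original holes. The new holes add at most $t\le\lambda t^2/2$.

Thus the procedure gives a $\lambda$-good state with probability at least $1/2$. For some fixed choice of helper slots, it succeeds for at least $n^t|\Omega_j(U)|/2$ choices of state and starting rows. It is injective on these choices, because pivots are bijections. ∎

**Lemma 4.3.** *Let $m_0\le m\le2n^{0.95}$ and assume $(H_m)$. Every hole set $S$ of level $m$ satisfies*
$$N(S)\le\zeta_m\exp(O(m^{1-\theta})).$$

*Proof.* Use the parameters of Lemma 4.2. Pin all but $s_1$ slots in each part to elements of $S$, so that $N(S)\le|\Omega_m(U)|$.

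Apply Lemma 4.2, and then use Lemma 4.1(b) to free up to $\lfloor\lambda t^2/2d\rfloor$ slots in one part. Repeat, permuting the parts as needed, until no pins remain. The total increase in level is
$$D=O\bigl(t+m/(\lambda t)\bigr)=O(\lambda^2m).$$
By (2), $|\Omega_{m+D}|\le2n^{3m+3D}\zeta_m$. Hence
$$N(S)\le\left(\frac{1+O(\lambda)}n\right)^{3m-3s_1}|\Omega_{m+D}|\le\zeta_m\exp\bigl(O(\lambda m+(s_1+D)\log n)\bigr).$$
Finally, $(s_1+D)\log n=O(\lambda m)$. ∎

Define $\phi_j(U)=n^{|U|}|\Omega_j(U)|/|\Omega_j|$. This depends only on $j$ and the set of pinned values.

**Lemma 4.4.** *Under the hypotheses of Lemma 4.3, a uniform state in $\Omega_m$ is $m^{-\theta/3}$-good for any given pool of size at least $m/2d$, with probability $1-n^{-\omega(1)}$. Moreover, $\phi_m(U)=O_{|U|}(1)$.*

*Proof.* If the holes were uniformly distributed, (4) and Hoeffding's inequality would bound the failure probability by $\exp(-\Omega(m^{1-2\theta/3}))$. By Lemma 4.3, their true law exceeds the uniform law by a factor at most $\exp(O(m^{1-\theta}))$. This proves the first claim.

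Lemma 4.1(b) now gives $\phi_m(U)\le2\phi_m(U^-)+n^{-\omega(1)}$ for bounded $|U|$. The second claim follows by induction. ∎

Now assume the hypotheses of Proposition B. For fixed $u$, let $D_u$ be the maximum of $|\phi_j(U)-\phi_j(U')|$ over $m\le j\le m+u$ and over pinnings $U,U'$ of the same set of at most $u$ slots.

**Lemma 4.5.** $D_u=O_u\bigl((m/n)D_{3u+4d}+1/n\bigr)$.

*Proof.* It suffices to treat pinnings $U_0+x$ and $U_0+x'$ that differ in one slot, say in $X$. We may assume that they pin exactly the first $u$ hole triples. To see this, permute the slots and average over the additional pinned values. Choices that use $x$ or $x'$ contribute $O(1/n)$ by Lemma 4.4.

In a uniform state of level $j$, take the helpers from $Y$-slots $u+1,\dots,u+d$. Define
$$\Theta(x,x')=n^{3u+1}\,\mathbb P(\text{the state obeys }U_0+x,\text{ and the walk from }x\text{ ends at }x').$$
Permuting the free $Y$-slots does not affect $\sigma$. So we could instead draw the helpers from $d$ disjoint free pools of size at least $j/2d$. Lemma 4.4 and the norm bound in Lemma 4.1(a) then give
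$$\Theta(x,x')=\phi_j(U_0+x)+O(n^{-2}).\tag{7}$$

Expand $\Theta(x,x')$ according to the *itinerary* $(b_i,x_i)_{1\le i\le d}$, where $x_0=x$ and $x_d=x'$. There are $n^{2d-1}$ possibilities. Put $z_i=x_{i-1}*b_i$ and $y_i=x_i*z_i$. Call an itinerary *generic* if the $4d$ vertices $b_i,z_i,x_i,y_i$ are distinct and are not pinned values.

*Nongeneric itineraries contribute $O(1/n)$.* Call $z_i$ *new* if it is neither pinned nor an earlier query. If $z_i$ is not new, then $x_i$ is already determined.

By Lemma 4.4, the probability of the pinning together with a specified itinerary is $O(n^{-3u-d-h})$, where $h$ is the number of new queries. Indeed, each helper costs a factor $1/n$. Specifying an edge of $M$ adds one level and three pins, which costs $O(n^2\cdot n^{-3})$ by (2). Specifying that $z_i$ and $x_i$ share a hole triple costs $O(jn^{-2})$.

So, up to a factor $O(n^{-3u})$, the itinerary is dominated by the following process. Draw each $b_i$ uniformly from $Y$, and draw $x_i$ uniformly from $X$ whenever $z_i$ is new. It suffices to show that this process is nongeneric and ends at $x'$ with probability $O(n^{-2})$.

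- If $z_d$ is not new, an earlier draw must equal $x'$, and $z_d$ must then repeat a query. This has probability $O(n^{-2})$.
- If $z_d$ is new, drawing $x_d=x'$ costs $1/n$. Nongenericity costs a further $O(1/n)$. Indeed, until the first coincidence, each of $b_i,z_i,x_i,y_i$ with $i<d$ is uniform when determined. So are $b_d$, $z_d$ and $x'*z_d$, and $x'*z_d=b_d$ requires $x_{d-1}=x'$.

*Generic itineraries almost cancel.* Fix a generic itinerary and the set $I$ of indices for which $z_i$ is a hole. Delete the edges $x_iy_iz_i$ with $i\notin I$. This shows that the number of corresponding states is
$$(j-u)_{|I|}\,|\Omega_{j+d-|I|}(U_I)|,$$
where $U_I$ pins the values
$$U_0\cup\{x_0,\dots,x_d\}\cup\{b_i,z_i:1\le i\le d\}\cup\{y_i:i\notin I\}.$$
The contribution to $\Theta$ is $\phi_{j+d-|I|}(U_I)$ times a coefficient that does not depend on the itinerary. By (2), this coefficient is $O(n^{1-2d}(j/n)^{|I|})$.

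Reversing the itinerary, with helpers $y_d,\dots,y_1$, is a bijection onto the generic itineraries from $x'$ to $x$. It changes the set $U_I$ only by replacing $b_i$ with $y_i$ for $i\in I$. Thus the terms with $I=\emptyset$ cancel exactly in $\Theta(x,x')-\Theta(x',x)$. The other terms contribute $O((m/n)D_{3u+4d})$. Now apply (7). ∎

We have $m/n\le n^{-0.05}$, and $D_u=O_u(1)$ by Lemma 4.4. Twenty applications of Lemma 4.5 give $D_u=O_u(1/n)$. Averaging over the pinned values yields
$$\phi_m(U)=1+O_{|U|}(1/n).\tag{8}$$
Finally, $q_m$ is the average of $\phi_m(\{x,y,z\})$ over $xyz\in L$. This proves Proposition B. ∎

## 5. Few holes: proof of Proposition C

Assume $(H_{m_0})$ and $m\le m_0$. Put
$$f=\lceil n^{0.01}\rceil,\quad \eta=f^{-\theta/2},\quad \rho=\frac{1+\eta}n,\quad \kappa=n^{0.03},\quad \ell=2\lceil\log_2n\rceil+1.$$
Note that $m_0\ell\eta=O(n^{-10^{-5}})$.

### 5.1 Pieces and explorations

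For a family $\mathcal F$ of states, let $\mathcal F(G)$ consist of those whose matching contains $G$.

A *piece* is a triple $(\mathcal F,W,Q)$ with the following properties. All states in $\mathcal F$ have the same hole triples, with union $S$, and contain a common matching $F$. We have $Q=S\cup V(F)$, and
$$|\mathcal F(G)|\le W\rho^{|G|}\tag{9}$$
for every set $G$ of edges disjoint from $Q$ with $|Q|+3|G|\le6f$. We call $W$ the *weight*. All our pieces will have $|Q|\le4f$.

**Lemma 5.1.** *All but at most $(n)_m^3\zeta_m/n$ states of $\Omega_m$ can be partitioned into pieces with $W=|\mathcal F|\ge\rho^f\zeta_m/n$ and $|Q|\le3m+3f$.*

*Proof.* Fix the hole triples. While the remaining family $\mathcal R$ has at least $\zeta_m/n$ members, choose $F$ with $|F|\le2f$ maximizing $\rho^{-|F|}|\mathcal R(F)|$.

If $f\le|F|=i\le2f$, Lemma 4.3 and the bound $\zeta_{m+i}\le2n^{-i}\zeta_m$ give
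$$\rho^{-i}|\mathcal R(F)|\le\zeta_m\exp\bigl(O(i^{1-\theta})-\eta i/2\bigr)<\zeta_m/n.$$
So the maximizer has $|F|<f$. Maximality gives (9) for $\mathcal R(F)$, and comparison with the empty matching gives the lower bound on its size. Remove this piece and continue. ∎

We can restrict a piece to the states containing a given set $G$ of edges disjoint from $Q$, and then make a fixed modification inside $Q\cup V(G)$. The result is a piece with weight $W\rho^{|G|}$ and set $Q\cup V(G)$. We call it a *child*.

An *exploration* of a piece begins with a list of two distinct vertices outside $Q$, both *pending*. It takes $O(\ell)$ steps. Each step selects a pending vertex $v$, which then ceases to be pending, and reveals the edge of $M$ through $v$. The other two vertices of this edge are listed, together with at most three new pending vertices.

We impose two requirements on the vertices listed at a step. They must be distinct from each other. Given the past, each must be a bijective function of the answer, as the answer ranges over the $n$ edges through $v$. The exploration *fails*, and stops, if a newly listed vertex lies in $Q$ or was listed before.

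At each step, only $O(f)$ answers cause failure. By (9), a given sequence of $i$ answers occurs for at most $W\rho^i\le2Wn^{-i}$ states. Therefore
$$\text{an exploration fails on at most }O(\ell f/n)\,W\text{ states.}\tag{10}$$

### 5.2 Routes and merging

Given a triple in $X\times Y\times Z$, a *step in direction* $P\in\{X,Y,Z\}$ queries the product of its two coordinates outside $P$. It replaces those two coordinates by the corresponding vertices of the edge of $M$ through the query.

A word in $X,Y,Z$ thus defines a *route*, in which all queries refer to the unchanged matching $M$. The route *exists* if its queries lie in pairwise distinct edges of $M$. An existing route from a hole triple can be carried out by pivots.

In an exploration, a *standard step* makes such a step and declares pending the queries of the new triple in the other two directions. This meets our requirements. In particular, the four listed vertices are distinct, because the retained coordinate differs from the queried vertex.

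Let $w_1$ be a random word $X?X?\cdots?X$ of length $\ell$, with each $?$ chosen independently and uniformly from $\{Y,Z\}$. Let $w_2$ be $Z$ followed by an independent word of the same kind. Write $w=(w_1,w_2)$.

For $\omega\in\Omega_m$ with $m\ge2$, follow $w_1$ from $\tau_1$ and $w_2$ from $\tau_2$. If both routes exist, call their final triples $(a,b,c)$ and $(a',b',c')$. Put
$$v=a*b,\qquad u=b'*c,\qquad y=u*v.$$
The *required edge* is $g=uyv$. Call $(\omega,w)$ *valid* if the routes exist and share no edge, and $g$ avoids all route edges and all holes. Call it *closing* if, in addition, $g\in M$.

A closing pair can be *merged*: carry out both routes, and replace $g$ by the two edges $abv$ and $ub'c$. This gives a state of level $m-1$ with hole triples $(a',y,c'),\tau_3,\dots,\tau_m$.

The result, the words $w$ and the vertex $v$ determine $\omega$. Indeed, $u=v*y$, the edges through $u$ and $v$ give $a,b,b',c$, and the pivots can then be undone. So for fixed $w$, merging is at most $(n-m+1)$-to-one.

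For a state $\omega$, let $\alpha(z)$ be the probability over $w_1$ that the first route exists and ends with $a*b=z$. Let $\beta(y')$ be the probability over $w_2$ that the second route exists and ends with $Y$-coordinate $y'$. A valid pair is *light* if
$$\alpha(v)\le\kappa/n\qquad\text{and}\qquad\beta(b')\le\kappa/n.$$
The required edge determines $v$. Together with $w_1$, it also determines $b'=u*c$. Hence, for every $\omega$ and $g$,
$$\mathbb P_w\bigl((\omega,w)\text{ is light and requires }g\bigr)\le\kappa^2/n^2.\tag{11}$$

The next lemma is the key step.

**Lemma 5.2.** *Let $\omega$ be uniform in a family $\mathcal F\subset\Omega_m$ with fixed hole triples and $|\mathcal F|\ge e^{-\sqrt n}\zeta_m$. Let $\mathcal E$ be any event determined by $w$ and the two routes. Then*
$$n\,\mathbb P(\text{closing},\ \mathcal E)\ge\mathbb P(\text{light},\ \mathcal E)-\eta,\qquad n\,\mathbb P(\text{closing and light})\le1+\eta.$$

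*Proof.* List the $k=n-m$ edges of $M$ in random order. Let $V_j$ be the union of the last $j$ edges, let $g_j$ be the first of those edges, and let $M_j$ consist of the first $k-j$ edges. Since the holes are fixed, $M_j$ determines $V_j$. By (3) and $e(V(M))\le k^2$,
$$\mathbb E\,e(V_j)\le E_j:=j+j^3/k.$$

Define a measure $\mu_j$ on pairs $(M_j,g)$ as follows: sample $M_j$, and give weight $1/E_j$ to each edge $g\subset V_j$ of $L$. Its total mass is at most $1$. Put the missing mass on an extra point, on which all functions below vanish.

The relative entropy of the law of $(M_j,g_j)$ with respect to $\mu_j$ is
$$\Delta_j=\log E_j-\mathbf H(g_j\mid M_j)\ge0.$$
By the chain rule,
$$\sum_j\Delta_j\le\log\frac{k!^3}{k^k}+\pi\sqrt n-\log(k!\,|\mathcal F|)=O(\sqrt n).$$
Choose $j\in[n^{0.9},2n^{0.9}]$ with $\Delta_j=O(n^{-0.4})$. By Pinsker's inequality, the two laws are within $O(n^{-0.2})$ in total variation.

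Let $p(M_j,g)$ be the probability over $w$ that both routes exist *in $M_j$*, share no edge, satisfy $\mathcal E$, and require $g$. Put $\psi=\min(n^2p,\kappa^2)$. Then
$$\mathbb E\,\psi(M_j,g_j)=\int\psi\,d\mu_j+O(n^{-0.14}).\tag{12}$$
By (11), $\psi$ is always at least the contribution of light pairs to $n^2p$.

Only closing pairs contribute to the left side of (12). Fix a closing pair. The probability that $g_j$ is its required edge and its routes lie in $M_j$ is $(1+O(\ell j/n))/k$. So, up to factors $1+O(\ell j/n)$, the left side lies between
$$n\mathbb P(\text{closing, light},\ \mathcal E)\qquad\text{and}\qquad n\mathbb P(\text{closing},\ \mathcal E).$$

Only valid pairs contribute to the integral. Fix a valid pair with required edge $g$. If $g\notin M$, then $g$ meets three edges of $M$, none of them on the routes. The probability that $g\subset V_j$ and the routes lie in $M_j$ is then $(1+O(\ell j/n))(j/k)^3$. If $g\in M$, the probability is larger, but the terms with $g\in M$ contribute at most $j\kappa^2/E_j=O(n^{-0.74})$ to the integral.

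Since $n^2(j/k)^3/E_j=1+O(n^{-0.8})$, the integral lies between $\mathbb P(\text{light},\mathcal E)$ and $1$, up to an error $O(n^{-0.09})$. Both claims now follow from (12), taking $\mathcal E$ trivial for the second. ∎

### 5.3 The lower bound

Call a piece *ready* if the first queries of the two routes lie outside $Q$. These are the query of $\tau_1$ in direction $X$ and the query of $\tau_2$ in direction $Z$.

**Lemma 5.3.** *Let $(\mathcal F,W,Q)$ be a ready piece of level $m\ge2$ with $\eta W\ge e^{-\sqrt n}\zeta_m$. For each $w$, merging disjoint subfamilies of $\mathcal F$ and applying a fixed permutation of the slots gives children $(\mathcal F',W',Q')$ with*
$$n\,\mathbb E_w\sum W'\le(1+\eta)^{2\ell+2}W,\qquad n\,\mathbb E_w\sum|\mathcal F'|\ge|\mathcal F|-O(\eta)W.$$
*If $m\ge3$, these children are ready.*

*Proof.* Write $\tau_3=(a'',b'',c'')$. If $m=2$, omit everything involving $\tau_3$.

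Explore the first route and then the second by standard steps, with two changes in the second route.

- At the penultimate step, which produces $a'$, also declare $a'*b''$ pending.
- At the last step, declare $u$, $y$ and $y*c''$ pending in place of the usual two queries.

These vertices are bijective functions of the respective answers. They are distinct from the others listed at the same step, because $c\ne v$, and because $b''$ and $c''$ lie in $Q$ while previously listed vertices do not.

Let $\mathcal E$ be the event that this exploration succeeds. It implies validity, and (10) bounds the number of states on which it fails.

To check lightness, choose an independent copy $w_1^*$ of $w_1$. With probability at least $1-1/n$, the words differ. At the first differing letter, the route of $w_1^*$ queries a vertex that is still pending. Continue the exploration along that route by standard steps. Unless it fails, the route ends with a newly listed value of $a*b$, which differs from $v$. The same argument applies to $w_2$ and $b'$. By (10),
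$$\sum_{\omega\in\mathcal F}\mathbb E_w\bigl[1_{\mathcal E}\,(\alpha(v)+\beta(b'))\bigr]=O(\ell f/n)W.\tag{13}$$
Markov's inequality and $\ell f/\kappa\le\eta$ now give
$$|\mathcal F|\,\mathbb P(\text{light},\ \mathcal E)\ge|\mathcal F|-O(\eta)W.$$

For each $w$ and each successful sequence of answers, restrict to the states that contain these answers and the required edge, and merge. This gives at most $n^{2\ell+1}$ children, each of weight $W\rho^{2\ell+2}$, which proves the first inequality. The second is trivial if $|\mathcal F|<\eta W$. Otherwise it follows from Lemma 5.2.

Finally, rearrange the first two hole triples as $(a'',y,c'')$ and $(a',b'',c')$. Their first queries are $y*c''$ and $a'*b''$. Both lie outside $Q'$, because the exploration succeeded. ∎

**Producing ready pieces at level $m_0$.** Start from the pieces of Lemma 5.1. Put $\lambda=m_0^{-\theta/3}$, and let $P$ consist of the $s=m_0-2$ slots of $Y$ outside $\tau_1$ and $\tau_2$.

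Choose $2d$ slots independently from $P$. Pivot the $X$-slot of $\tau_2$ with the first $d$ of them, and then the $Z$-slot of $\tau_1$ with the others. This is a bijection of $\Omega_{m_0}$. Split each piece into children according to the original edges encountered outside $Q$. The total weight grows by a factor at most $(1+\eta)^{2d}$.

For a uniform state, Lemmas 4.4 and 4.1(a) show that both walks are clean with probability $1-O(\lambda)$. They also show that the endpoints are almost uniform, so the two first queries avoid the original $Q$ with probability $1-O(\lambda)$.

Each query also avoids the $2d$ visited blocks with probability $1-O(\lambda)$, for the following reasons.

- Before the last step of its own walk, the query has $s$ equally likely values. So it is unlikely to lie in an earlier block.
- The last block of its own walk contains one of its two defining holes but not the other. So it does not contain the query.
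- Each later block is uniform among $s$ disjoint blocks.

Thus the ready children contain $(1-O(\lambda))|\Omega_{m_0}|$ states in expectation.

**Iteration.** Apply Lemma 5.3 repeatedly. The sets $Q$ grow by $O(m_0\ell)$ in total, and the weights at level $m$ are at least $n^{-O(f)}\zeta_m$. So the hypotheses continue to hold.

After multiplication by $n^{m_0-m}$, the expected total weight at level $m$ is at most $2|\Omega_{m_0}|$. With the same normalization, the expected total size is therefore at least $(1-O(\lambda+m_0\eta))|\Omega_{m_0}|$.

For fixed random choices, each state of level $m$ is counted at most $\prod_{j=m+1}^{m_0}(n-j+1)$ times. By (2),
$$\nu_m\ge\bigl(1-O(\lambda+m_0\eta)\bigr)\nu_{m_0}\qquad(1\le m\le m_0).\tag{14}$$
In particular, $\nu_m\ge1/3$.

### 5.4 The upper bound

Let $2\le m\le m_0$. Apply Lemma 5.2 to each choice of hole triples with $N(S)\ge e^{-\sqrt n}\zeta_m$. By (14), the other choices are negligible. So, for uniform $\omega\in\Omega_m$,
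$$\mathbb P(\text{closing and light})\le(1+O(\eta))/n.\tag{15}$$

We now show that almost every attempt to reverse a merge gives a light closing pair. By Lemma 5.1 and (14), all but a fraction $O(1/n)$ of $\Omega_{m-1}$ is partitioned into pieces with $W=|\mathcal F|$. Fix such a piece, with first hole triple $(a',y,c')$.

Choose $w$ and a uniform $v\in Z$, and put $u=v*y$. With probability $1-O(f/n)$, both $u$ and $v$ lie outside $Q$. Explore as follows.

1. Query $u$, obtaining an edge $ub'c$. Declare $b'*c'$ pending.
2. Query $v$, obtaining an edge $abv$. Declare $b*c$ pending. It differs from $a$ because $c\ne v$.
3. By standard steps, follow the reverse of $w_1$ from $(a,b,c)$ and the reverse of $w_2$ from $(a',b',c')$. Both reversed words begin with $X$, so their first queries are pending.

If the exploration succeeds, replace $ub'c$ and $abv$ by $uyv$, and carry out the two reversed routes. This gives a state $\omega\in\Omega_m$. The pair $(\omega,w)$ is closing, and merging it recovers the original state and $v$.

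The proof of (13) applies here too. Consider an independent copy of $w_1$ or $w_2$. At the first differing letter, its forward route in $\omega$ is at a triple that the reversed route produced by a step in direction $Y$ or $Z$. It now asks for the query in the other of these two directions, which is still pending.

From there, unless the continued exploration fails, it meets only unrevealed edges. These are the same in the old and new matchings. It ends with a newly listed value, different from $v$ or $b'$ respectively. By (10) and Markov's inequality, we obtain a light closing pair with probability $1-O(\eta)$.

For each $w$, the map from the original state and $v$ to $\omega$ is injective. With (15), this gives
$$(1-O(\eta))\,n\,|\Omega_{m-1}|\le(1+O(\eta))\,|\Omega_m|/n.$$
By (2), $q_m\le1+O(\eta)$. Hence $\nu_m\le(1+O(m_0\eta))\nu_{m_0}$ for $1\le m\le m_0$. Together with (14), this proves Proposition C and Theorem 1. ∎

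## 6. Proofs of the corollaries

*Proof of Corollary 2.* Each transversal contains $n$ near-transversals, and each near-transversal extends in at most one way. So there are at most $N_1/n$ transversals.

Suppose the square is the table of an abelian group whose elements sum to zero. Summing over a near-transversal shows that its missing row, column and symbol satisfy $x+y=z$. Thus every near-transversal extends, and there are exactly $N_1/n$ transversals. For $n\not\equiv2\pmod4$, take $\mathbb Z_n$ if $n$ is odd, and $\mathbb Z_2\times\mathbb Z_{n/2}$ if $4\mid n$. ∎

*Proof of Corollary 3.* We have
$$I_m=\frac{n!^2}{n^n}\cdot\frac{n^m(n)_m}{m!^3}.$$
For $m=n^{2/3}+tn^{1/3}$ with $t$ bounded, Stirling's formula shows that the second factor is
$$(1+o(1))\,(2\pi)^{-3/2}n^{-1}\exp\left(3n^{2/3}-\tfrac12n^{1/3}-\tfrac32\left(t+\tfrac13\right)^2\right).$$
The sequence $I_m$ is log-concave, so its tails decay at least exponentially in $|t|$. Also $N_0\le N_1$. Summing with Theorem 1 gives the stated total, and shows that the mean level is $(1+o(1))n^{2/3}$.

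By (8), at each level $m_0\le m\le n^{0.95}$, a given vertex is a hole with probability $(1+O(1/n))m/n$. The other levels are negligible, and the second assertion follows. ∎
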